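\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{exam}{Example}
\newtheorem{rema}{Remark}[section]
\def\R{\mathbb{R}}
\def\Rz{\mathcal{R}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\p{\partial}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\ns{\nu^{\sharp}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Fill-ins and the Riesz transform]{Fill-ins with nonnegative scalar curvature and the Riesz transform in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inequalities of Shi--Tam and Lu--Miao restrict the boundary mean curvature $H$ of a compact manifold with nonnegative scalar curvature and given boundary metric. We find a condition on $H>0$ which, up to a constant factor, is both necessary and sufficient for the existence of a spin fill-in: the Riesz transform of the boundary must be bounded on $L^2(H\,d\sigma)$ with controlled norm. This holds in every dimension and for every boundary metric that has a mean convex spin fill-in at all. The existence part needs no spin assumption. As a consequence, the amount of mean curvature that can concentrate on a compact set is comparable to its Lipschitz harmonic capacity. In particular, a set of finite codimension one measure can carry such a concentration exactly when it is not purely unrectifiable.
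\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(\Sigma^n,\gamma)$, $n\ge2$, be a closed connected Riemannian manifold and $H$ a smooth function on it. A \emph{fill-in} of $(\Sigma,\gamma,H)$ is a compact connected $(\Omega^{n+1},g)$ with nonnegative scalar curvature whose boundary is the disjoint union of $(\Sigma,\gamma)$, with mean curvature $H$, and a possibly empty minimal hypersurface $\Sigma_H$. For $H\ge0$, let $\Rz(H)$ be the least constant such that
\[
\int_\Sigma H|\nabla u|^2\,d\sigma\le \Rz(H)^2\int_\Sigma Hf^2\,d\sigma
\quad\text{whenever $\Delta u-fH$ is constant.}
\]
Thus $\Rz(H)$ is the norm on $L^2(H\,d\sigma)$ of the Riesz transform $f\mapsto\nabla\Delta^{-1}(fH)$. It is homogeneous of degree one in $H$. We prove that this number decides, up to a constant, whether a fill-in exists.

\begin{theo}\label{thm-main}
Let $(\Sigma^n,\gamma)$ be as above.
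\begin{enumerate}
\item[(i)] There is $C>0$ such that $\Rz(H)\le C$ whenever $H>0$ and $(\Sigma,\gamma,H)$ has a spin fill-in.
\item[(ii)] Suppose $(\Sigma,\gamma,H_0)$ has a fill-in $(\Omega,g_0)$, spin or not, for one function $H_0>0$. Then there is $c>0$ such that, for every smooth $H>0$ with $\Rz(H)\le c$, the manifold $\Omega$ carries a fill-in of $(\Sigma,\gamma,H)$ with positive scalar curvature.
\end{enumerate}
\end{theo}

\begin{rema}
The hypothesis of (ii) is clearly necessary. It holds for any mean convex hypersurface that bounds a domain in $\R^{n+1}$, or bounds one together with the horizon in a Schwarzschild manifold. It also holds whenever $\gamma$ has positive scalar curvature: take $dt^2+(1+s(1-t)^2)\gamma$ on $\Sigma\times[0,1]$ with $s>0$ small. When $n=2$, all orientable fill-ins are spin.
\end{rema}

\begin{rema}
The criterion has a geometric form. Fix a small $r_0>0$. For a measure $\mu$ on $\Sigma$ with total mass $|\mu|$, put
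\[
\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^{n-1}},\qquad
\beta_\mu(x,r)^2=\inf_L\frac1{r^{n+1}}\int_{B(x,r)}\dist(\exp_x^{-1}a,L)^2\,d\mu(a),
\]
where $L$ ranges over the affine hyperplanes of $T_x\Sigma$. Let $\theta^*_\mu=\sup\theta_\mu$ and
\begin{equation}\label{eq-norm}
J(\mu)=\int_\Sigma\int_0^{r_0}\beta_\mu^2\,\theta_\mu\,\frac{dr}{r}\,d\mu,\qquad
\|\mu\|=\theta^*_\mu+\sup_{0\ne\mu'\le\mu}\Big(\frac{J(\mu')}{|\mu'|}\Big)^{1/2}.
\end{equation}
By a theorem of D\k{a}browski and Tolsa \cite{DT}, $\Rz(H)$ is comparable to $\|H\,d\sigma\|$; see Proposition \ref{prop-norm}. So $H\,d\sigma$ can be at most as dense as a hypersurface of $\Sigma$, and at most of the scales where it is that dense it must lie close to a hyperplane.
\end{rema}

Part (ii) follows from a deformation theorem which assumes no sign of any curvature.

\begin{theo}\label{thm-deform}
Let $\Sigma$ be a boundary component of a compact manifold $(\Omega^{n+1},g_0)$, $n\ge2$, and let $\delta>0$. There is $\ep>0$ with the following property. For every smooth $h\ge0$ on $\Sigma$ with $\Rz(h)\le\ep$, there is a smooth metric $g$ which induces the same metric on $\Sigma$ as $g_0$, equals $g_0$ outside the $\delta$-neighborhood of $\Sigma$, and satisfies
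\[
|g-g_0|\le\delta,\qquad R_g\ge R_{g_0}-\delta,\qquad H_g\ge H_{g_0}+h-\delta .
\]
\end{theo}

Mean curvature can concentrate along the edges of a convex polyhedron. Theorem \ref{thm-main} identifies all sets on which it can concentrate while the boundary metric stays fixed. For a compact $E\subset\Sigma$, define
\[
\Lambda(E)=\inf_{O\supset E\text{ open}}\ \sup\Big\{\int_OH\,d\sigma:\ H>0,\ (\Sigma,\gamma,H)\text{ has a spin fill-in}\Big\}.
\]
The Lipschitz harmonic capacity $\mathrm{cap}(E)$ of a compact $E\subset\R^n$ is the supremum of $|\la\Delta f,1\ra|$ over $1$-Lipschitz functions $f$ on $\R^n$ that are harmonic off $E$.

\begin{theo}\label{thm-cap}
Suppose $(\Sigma,\gamma)$ has a spin fill-in with positive mean curvature, and fix a small closed coordinate ball in $\Sigma$. There is $C$ such that every compact subset $E$ of this ball satisfies
\[
C^{-1}\mathrm{cap}(E)\le\Lambda(E)\le C\,\mathrm{cap}(E).
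\]
If $\mathcal H^{n-1}(E)<\infty$, then $\Lambda(E)=0$ if and only if $E$ is purely $(n-1)$-unrectifiable.
\end{theo}

We turn to the background of these results. Shi and Tam \cite{ST} proved that if $(\Sigma,\gamma)$ is a strictly convex Euclidean hypersurface with mean curvature $H_0$, then a spin fill-in with $H>0$ satisfies $\int H\,d\sigma\le\int H_0\,d\sigma$. Lu and Miao \cite{LM} included the horizon. For $n<7$, for suitable $2$-convex hypersurfaces in the Schwarzschild manifold of mass $m$, and for outermost $\Sigma_H$, they showed
\begin{equation}\label{eq-LM}
m+\frac1{n\omega_n}\int_\Sigma N(H_m-H)\,d\sigma\ge\frac12\Big(\frac{|\Sigma_H|}{\omega_n}\Big)^{\frac{n-1}n},
\end{equation}
where $N$ is the static potential, $H_m$ is the reference mean curvature and $\omega_n=|\mathbb S^n|$. For other boundary metrics, Gromov \cite{Gr} conjectured an upper bound for $\int H\,d\sigma$. Such bounds were obtained by Shi, Wang and Wei \cite{SWW}, by B\"ar \cite{Ba}, and by Frenck, Hanke and Hirsch \cite{FHH}.

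These are necessary conditions in the underlying problem of deciding which data $(\Sigma,\gamma,H)$ have a fill-in. For spheres of positive Gauss curvature, Jauregui \cite{J} showed that $(\Sigma,\gamma,\lambda H)$ has a fill-in when $\lambda$ is below a threshold $\lambda_0(H)$ and has none above it; see also \cite{JMT}. The sufficient conditions known to us, such as those in \cite{J,SWWZ}, require $H$ to be small pointwise. There is an unbounded gap between these and the integral conditions above.

Theorem \ref{thm-main} closes this gap up to a constant. Under the hypothesis of Theorem \ref{thm-cap}, the threshold for spin fill-ins satisfies
\begin{equation}\label{eq-threshold}
c\,\Rz(H)^{-1}\le\lambda_0(H)\le C\,\Rz(H)^{-1}\qquad\text{for all }H>0.
\end{equation}
The upper bound is a short consequence of the following result of Hijazi and Montiel. The main work of this paper is the lower bound, which says that their obstruction is the only one, up to a constant.

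\begin{theo}[\cite{HM}]\label{thm-HM}
Let $\Omega$ be a compact spin manifold with nonnegative scalar curvature whose boundary has mean curvature $H>0$, and let $\D$ be the induced Dirac operator on $\p\Omega$. Then $\int_{\p\Omega}H|\psi|^2\le4\int_{\p\Omega}H^{-1}|\D\psi|^2$ for every spinor field $\psi$ along $\p\Omega$.
\end{theo}

\begin{exam}
The Hardy--Littlewood--Sobolev inequality gives $\Rz(H)\le C\|H\|_{L^n}$. So in the setting of Theorem \ref{thm-main}(ii), every $H>0$ with small $L^n$ norm has a fill-in. For spin fill-ins no smaller exponent will do, since $L^p$ with $p<n$ does not control $\theta^*$.
\end{exam}

\begin{exam}
Let $E$ be a purely unrectifiable self-similar Cantor set of dimension $n-1$ in a coordinate ball, and let $H_k>0$ be mollifications of $\mathcal H^{n-1}|_E+d\sigma$ at scales tending to zero. Then $\int_{B(x,r)}H_k\le Cr^{n-1}$ for all $x,r,k$, yet $\lambda_0(H_k)\to0$ by Theorem \ref{thm-cap}. Hence there are data with no spin fill-in whose total mean curvature is arbitrarily small, even at every location and scale. An inequality like \eqref{eq-LM} does not detect them.
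\end{exam}

\begin{rema}
We make no claim about the size of $C/c$, and we do not know whether the spin assumption can be removed from Theorem \ref{thm-main}(i).
\end{rema}

The proof of Theorem \ref{thm-deform} runs as follows. Given a measure $\nu$ on $\Sigma$, let $W(x,t)$ be its Newtonian potential mollified at scale $t$, where $t$ is the distance to the boundary. Let $S$ be the Hessian of $W$ in all $n+1$ variables, and deform the metric by the endomorphism $I-tS$. This adds $\nu$ to the mean curvature. In a half-space, if $\nu$ is uniform on a hyperplane of the boundary, then $S$ has rank one and the new metric is exactly a flat wedge. In general the scalar curvature changes by the divergence of a field linear in the $2\times2$ minors of $S$, plus a term of second order in the distance from $S$ to rank one.

A bound on $\Rz(\nu)$ gives a Carleson estimate for that distance. We can then cancel the divergence and push the second order term to the boundary, at the cost of a loss $\E$ in mean curvature. The loss is not bounded pointwise, but $\Rz(\E)$ is much smaller than $\Rz(\nu)$. Brouwer's theorem then provides a measure $\nu$ that contains both $h$ and its own loss.

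Section \ref{sec-riesz} collects the facts we need about the Riesz transform. Section \ref{sec-flat} shows that $S$ is close to rank one in the Euclidean model. Section \ref{sec-carleson} estimates the loss and solves a divergence equation. Theorem \ref{thm-deform} is proved in Section \ref{sec-deform}, and Theorems \ref{thm-main} and \ref{thm-cap} in Section \ref{sec-apps}.

\section{The Riesz transform of a measure}\label{sec-riesz}

Mean curvature is the trace of the second fundamental form and is positive for a Euclidean ball. Balls are closed, and a function $H\ge0$ is identified with $H\,d\sigma$. Constants implied by $\lesssim$, $\approx$ and $O(\cdot)$ may depend on the fixed background data, but never on the measures involved.

In $\R^n$ we use \eqref{eq-norm} with $r_0=\infty$. Call a kernel $k$ \emph{admissible} if it is odd and $|\p^jk(z)|\lesssim|z|^{1-n-j}$ for $j\le2$. Write $T_s\mu(x)=\int_{|x-a|>s}k(x-a)\,d\mu(a)$, and let $\|T_\mu\|$ be the supremum over $s>0$ of the norm of $f\mapsto T_s(f\mu)$ on $L^2(\mu)$. For $k(z)=z/|z|^n$ we write $\|R_\mu\|$. If $\mu$ has bounded density, then by Cotlar's inequality the truncation can be omitted, up to a constant factor and an error $O(\theta^*_\mu)$; see \cite{T2}. We use the following known results.

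\begin{theo}\label{thm-known}
Let $\mu,\mu_1,\mu_2$ be compactly supported measures on $\R^n$ with finite $\theta^*$, and let $k$ be admissible.
\begin{enumerate}
\item[(a)] {\rm(\cite{DT}; \cite{AT} for $n=2$)} $J(\mu)\lesssim(\theta^*_\mu+\|R_\mu\|)^2|\mu|$.
\item[(b)] {\rm(\cite{GS})} $\sup_s\int|T_s\mu|^2d\mu\lesssim(\theta^*_\mu)^2|\mu|+J(\mu)$.
\item[(c)] {\rm(The $T1$ theorem, \cite{NTV})} Fix $\lambda\ge1$. If $\int_B|T_s(\mu|_B)|^2d\mu\le M^2\mu(\lambda B)$ for all balls $B$ and all $s$, then $\|T_\mu\|\lesssim\theta^*_\mu+M$.
\item[(d)] {\rm(\cite[Proposition 3.1]{NToV})} If $\theta^*_{\mu_i}+\|R_{\mu_i}\|\le1$ for $i=1,2$, then $\|R_{\mu_1+\mu_2}\|\lesssim1$.
\end{enumerate}
\end{theo}

Applying (a) to each $\mu'\le\mu$, and combining (b) with (c), we get
\begin{equation}\label{eq-euc}
\|\mu\|\approx\theta^*_\mu+\|R_\mu\|,\qquad \|T_\mu\|\lesssim\|\mu\|,
\end{equation}
and, for any fixed $\lambda\ge1$,
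\begin{equation}\label{eq-balls}
\|\mu\|^2\lesssim(\theta^*_\mu)^2+\sup_B\frac{J(\mu|_B)}{\mu(\lambda B)}.
\end{equation}

These statements transfer to $\Sigma$. After a smooth change of coordinates, the new $\beta(x,r)^2$ is $\lesssim\beta(x,Cr)^2+r^2\theta(x,Cr)$. Scales above any fixed one contribute $O((\theta^*_\mu)^2|\mu|)$ to $J(\mu)$. Hence $\|\mu\|$ may be computed in a chart when $\mu$ is supported in a compact part of it, and $\|\mu\|\approx\max_j\|\mu|_{O_j}\|$ for any fixed finite open cover $\{O_j\}$. In particular,
\begin{equation}\label{eq-sum}
\|\mu_1+\mu_2\|\lesssim\|\mu_1\|+\|\mu_2\|\qquad\text{on }\Sigma.
\end{equation}

The next proof freezes coefficients, as is done for single layer potentials in \cite{MMPT}.

\begin{prop}\label{prop-norm}
Let $\mathcal K$ be $\nabla\Delta^{-1}$, or the inverse of an invertible spin Dirac operator on $\Sigma$. For bounded $H\ge0$, the norm of $H^{1/2}\mathcal KH^{1/2}$ on $L^2(d\sigma)$ is comparable to $\|H\|$. In particular $\Rz(H)\approx\|H\|$.
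\end{prop}

\begin{proof}
Let $\mu=H\,d\sigma$, and let $M$ be the norm in question. It is also the norm of $f\mapsto\mathcal K(f\mu)$ on $L^2(\mu)$. In normal coordinates and an orthonormal frame on a ball $B_\rho$, the kernel of $\mathcal K$ is
\[
k(x,x-a)+O(|x-a|^{3/2-n}).
\]
Here $k(x,\cdot)$ is smooth, odd and homogeneous of degree $1-n$, and $k(0,z)$ is a nonzero multiple of $z/|z|^n$ or of Clifford multiplication by it. By Schur's test, the remainder defines an operator of norm $O(\theta^*_\mu)$ on $L^2(\mu)$. Expanding $k(x,\cdot)-k(0,\cdot)$ in spherical harmonics and using \eqref{eq-euc}, we see that this kernel has norm at most $C\rho\,\|\mu|_{B_\rho}\|$ on $L^2(\mu|_{B_\rho})$. Fix $\rho$ small and cover $\Sigma$ by such balls. Then \eqref{eq-euc} gives $\|\mu\|\approx\theta^*_\mu+M$.

It remains to show $\theta^*_\mu\lesssim M$. Choose a ball $B$ of radius $r\le\rho$ whose density $\theta_\mu(B)$ is at least half the supremum over such balls. Then $\theta_\mu(B)\approx\theta^*_\mu$. Fix a small $s>0$ and cover $B$ by boundedly many balls of radius $s^2r$. One of them, $B_1$, has mass $\gtrsim\mu(B)$. The concentric ball of radius $sr$ has mass at most $2s^{n-1}\mu(B)\le\mu(B)/2$. So another one, $B_2$, at distance at least $sr/2$ from $B_1$, also has mass $\gtrsim\mu(B)$. If $s$ and $\rho$ are small, the kernel on $B_1\times B_2$ is, with small relative error, a constant multiple of an isometry, of size $\gtrsim r^{1-n}$. Testing on constant sections over $B_1$ and $B_2$ gives $M\gtrsim r^{1-n}\mu(B)$.
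\end{proof}

\section{Flatness estimates in Euclidean space}\label{sec-flat}

A \emph{flat measure} on $\R^n$ is $\lambda=c\,\mathcal H^{n-1}|_L$, where $c\ge0$ and $L$ is a hyperplane. For an integer $N_0$ to be fixed, let
\[
d_{x,r}(\mu,\lambda)=\sup\Big\{r^{1-n}\Big|\int\phi\Big(\frac{\cdot-x}r\Big)\,d(\mu-\lambda)\Big|:\ \phi\in C^\infty_c(\{|z|<1\}),\ \|\phi\|_{C^{N_0}}\le1\Big\},
\]
and let $\alpha_\mu(x,r)$ be the minimum of $d_{x,r}(\mu,\lambda)$ over flat $\lambda$. These are Tolsa's $\alpha$-numbers \cite{T1}, with smoother test functions. Note that $\alpha_\mu\le\theta_\mu$, and that $\alpha_\mu(x,r)\lesssim\alpha_\mu(x',r')$ if $B(x,r)\subset B(x',r')$ and $r'\lesssim r$.

\subsection{A square function estimate}
The number $\beta$ only measures the distance of $\mu$ from a hyperplane, whereas $\alpha$ also measures its uniformity along the hyperplane. We obtain uniformity from a telescoping cubic energy. Related estimates are in \cite{T1} for Ahlfors regular measures and in \cite{T3} for planar measures.

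\begin{lemm}\label{lem-alpha}
If $N_0=N_0(n)$ is large enough, every compactly supported $\mu$ satisfies
\[
\sum_{r\in2^{\mathbb Z}}\int\alpha_\mu(a,r)^2\,d\mu(a)\lesssim\|\mu\|^2|\mu|.
\]
\end{lemm}

\begin{proof}
\emph{Step 1: an identity on $\R^{n-1}$.} Let $\psi$ be a smooth radial probability density on $\R^{n-1}$ which is positive exactly on the open unit ball. Write $\psi_s$ for its mass preserving dilates. Put $p=\psi*\psi_{1/2}*\psi_{1/4}*\cdots$ and $q^j=\psi*\dots*\psi_{2^{1-j}}$ for $j\ge1$. Then $p=q^j*p_{2^{-j}}$. Both $p$ and $q^j$ are supported in $B(0,2)$ and are bounded below on $B(0,1/2)$, uniformly in $j$.

For a finite measure $f$ on $\R^{n-1}$, let $u_j=p_{2^{-j}}*f$ and $u=p*f=q^j*u_j$. Define
\[
G_j(a;f)=\iint q^j(x-x')\big[p_{2^{-j}}(x'-a)+2p(x-a)\big]\big(u_j(x')-u(x)\big)^2dx\,dx'.
\]
Using $(s+2s')(s-s')^2=s^3-3ss'^2+2s'^3$ and the lower bounds on $p$ and $q^j$, we find
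\begin{equation}\label{eq-G}
\int G_j(a;f)\,df(a)=\int u_j^3-\int u^3,\qquad
G_j(a;f)\gtrsim\inf_{c\in\R}\int_{B(a,1/4)}|u_j-c|^2 .
\end{equation}
Write $G_j(a;f)=\iint G_j(a,b,c)\,df(b)\,df(c)$ and $\int u^3=\iiint I\,df\,df\,df$ with $I$ symmetric. For such three point kernels put $I_r=r^{2-2n}I(\cdot/r)$. The identity in \eqref{eq-G} says that the symmetrization of $G_j$ is $I_{2^{-j}}-I$.

\emph{Step 2: extension to $\R^n$.} The kernels $G_j$ and $I$ are smooth, invariant under isometries, and vanish on triples of diameter greater than $8$. By Schwarz's theorem \cite{Sc}, a smooth function invariant under a compact linear group is a smooth function of generators of the polynomial invariants. So $G_j$ and $I$ are smooth functions of the three squared distances. By the open mapping theorem, the $C^1$ norm of such a function on a compact set can be bounded by a fixed $C^k$ norm of the kernel. We cut these functions off so that they vanish when a distance exceeds $9$, and use them to define $G_j$ and a symmetric $I$ on triples in $\R^n$. Then $G_j$ and $I_{2^{-j}}$ are $C2^{Mj}$-Lipschitz in the squared distances, for some $M=M(n)$.

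Given $a$ and $r$, let $L$ be the hyperplane \emph{through $a$} that minimizes
\[
w(a,r)=\theta_\mu(a,9r)\,r^{-n-1}\int_{B(a,9r)}\dist(\cdot,L)^2d\mu .
\]
Let $f_{a,r}$ be the orthogonal projection of $\mu|_{B(a,9r)}$ to $L$. If $a$ lies in a ball $B$ of radius $9r$, we may compare $L$ with the translate through $a$ of the best hyperplane for $2B$. This gives $\int_Bw\,d\mu\lesssim\beta_\mu(2B)^2\theta_\mu(2B)\mu(2B)$, and hence
\begin{equation}\label{eq-w}
\sum_r\int w(a,r)\,d\mu(a)\lesssim J(\mu).
\end{equation}

Projection to $L$ changes the squared distances in a triple $(a,b,c)$ by at most $2\dist(b,L)^2+2\dist(c,L)^2$. Therefore
\[
G_{j,r}(a;f_{a,r})=\iint G_{j,r}(a,b,c)\,d\mu(b)\,d\mu(c)+O(2^{Mj}w(a,r)).
\]
The kernel $\mathrm{Sym}\,G_{j,r}-I_{2^{-j}r}+I_r$ vanishes on triples in $L$. For the same reason, its integral in $b$ and $c$ is $O(2^{Mj}w(a,r))$. Now integrate in $a$ and sum over a finite range of dyadic $r$. The terms $\iiint I_r\,d\mu^3$ telescope, and each is $O((\theta^*_\mu)^2|\mu|)$. With \eqref{eq-w}, we obtain
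\begin{equation}\label{eq-Gsum}
\sum_r\int G_{j,r}(a;f_{a,r})\,d\mu(a)\lesssim2^{Mj}\|\mu\|^2|\mu| .
\end{equation}

\emph{Step 3: testing.} Scale so that $r=1$, and write $f=f_{a,1}$. Let $\phi$ be supported in $B(a,1/16)$ with bounded $C^{N_0}$ norm. By the Cauchy--Schwarz inequality, $\int\phi\,d\mu=\int\phi\,df+O(w^{1/2})$. Fix a bump function $\phi_0\ge0$ on $L\cap B(a,1/16)$ with integral one. Put $c=\int\phi_0\,df$ and $\Psi=\phi|_L-(\int_L\phi)\phi_0$, so that $\int\phi\,df-c\int_L\phi=\int\Psi\,df$.

Define $\Psi_6=\Psi$ and $\Psi_{j+1}=\Psi_j-p_{2^{-j}}*\Psi_j$. Each $\Psi_j$ has integral zero and is supported in $B(a,1/4)$. Each step at most doubles every $C^k$ norm, and each of the last $N_0$ steps trades one derivative for a factor $O(2^{-j})$. So $|\Psi_j|\lesssim2^{(1-N_0)j}$, and by \eqref{eq-G},
\[
\Big|\int\Psi\,df\Big|=\Big|\sum_j\int\Psi_ju_j\Big|\lesssim\sum_j2^{(1-N_0)j}G_j(a;f)^{1/2}.
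\]
Thus $\alpha_\mu(a,r/16)\lesssim w(a,r)^{1/2}+\sum_j2^{(1-N_0)j}G_{j,r}(a;f_{a,r})^{1/2}$. If $N_0>1+M/2$, the lemma follows from \eqref{eq-w} and \eqref{eq-Gsum}.
\end{proof}

\subsection{The Hessian of the mollified potential}

\begin{lemm}\label{lem-flat}
Let $G$ be a $1$-Lipschitz function on the space of affine hyperplanes that vanishes on those missing $B(0,1)$. For flat measures $\lambda=c\,\mathcal H^{n-1}|_L$ and $\lambda'=c'\mathcal H^{n-1}|_{L'}$,
\[
|cG(L)-c'G(L')|\lesssim d:=d_{0,2}(\lambda,\lambda').
\]
\end{lemm}

\begin{proof}
We may assume that $L'$ meets $B(0,1)$. If $L$ misses $B(0,3/2)$, a bump function in that ball gives $c'\lesssim d$, which suffices.

Otherwise, let $\phi\ge0$ be a bump function in $B(0,2)$ equal to one on $B(0,7/4)$. Let $y$ be the signed distance to $L$, and put $s=\sup_{L'\cap B(0,2)}|y|$. This is comparable to the distance between $L$ and $L'$. If $s>0$, let $y'$ be the affine function that equals $y/s$ on $L'$ and is constant along the normals of $L'$. Testing with $\phi yy'$ gives $c's\lesssim d$. Testing with $\phi$ then gives $|c-c'|\lesssim d$. These two bounds imply the claim.
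\end{proof}

Let $\Gamma$ be the fundamental solution of $\Delta$ on $\R^n$. Fix a smooth radial probability density $\varphi$ supported in the unit ball, and put $K(z,t)=(\varphi_t*\Gamma)(z)$. This is radial in $z$ and equals $\Gamma(z)$ for $|z|\ge t$. With $\p$ denoting derivatives in both $z$ and $t$,
\begin{equation}\label{eq-K}
|\p^jK|\lesssim(|z|+t)^{2-n-j},\qquad j\ge1.
\end{equation}
Define the $(n+1)\times(n+1)$ matrix $S_\mu(z,t)=\int\p^2K(z-a,t)\,d\mu(a)$.

Suppose $\lambda=c\,\mathcal H^{n-1}|_L$ is flat, and let $y$ be the signed distance to $L$. Then $S_\lambda$ is the Hessian of $\varphi_t*(c|y|/2)$. This function depends only on $(y,t)$ and is homogeneous of degree one in these variables. Hence \emph{$S_\lambda$ has rank at most one everywhere}. Moreover, $S_\lambda=0$ where $|y|>t$.

\begin{lemm}\label{lem-rank}
For each finite, compactly supported $\mu$ and each $t>0$, there is a flat $\lambda$ such that at the point $(0,t)$,
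\[
t|S_\lambda|+t^2|\p S_\lambda|\lesssim\theta_\mu(0,4t),\qquad
t|S_\mu-S_\lambda|+t^2|\p(S_\mu-S_\lambda)|\lesssim\sum_{j\ge0}2^{-j}\alpha_\mu(0,2^jt).
\]
\end{lemm}

\begin{proof}
Scale so that $t=1$. Let $\lambda_j$ realize $\alpha_j=\alpha_\mu(0,2^{j+2})$, and take $\lambda=\lambda_0$. Let $k(a)$ be an entry of $\p^2K(-a,1)$ or of $\p^3K(-a,1)$. Since $\int_Lk=0$ when $L$ misses $B(0,1)$, the first estimate follows from Lemma \ref{lem-flat} with $\lambda'=0$.

Write $k=\sum_{j\ge0}k_j$ by a dyadic partition of unity, with $k_j$ supported in $\{|a|<2^j\}$. By \eqref{eq-K}, $|\int k_j\,d(\mu-\lambda_j)|\lesssim2^{-j}\alpha_j$. Let $k_{\ge j}=\sum_{i\ge j}k_i$. Its integral over $L$ vanishes when $L$ misses $B(0,2^j)$. So Lemma \ref{lem-flat}, rescaled, gives
\[
\Big|\int k_{\ge j}\,d(\lambda_j-\lambda_{j-1})\Big|\lesssim2^{-j}\alpha_j,\qquad
\Big|\int k_{\ge j+1}\,d\lambda_j\Big|\lesssim2^{-j}\theta_\mu(0,2^{j+2})\to0 .
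\]
Summation by parts yields
\[
\int k\,d(\mu-\lambda_0)=\sum_{j\ge0}\int k_j\,d(\mu-\lambda_j)+\sum_{j\ge1}\int k_{\ge j}\,d(\lambda_j-\lambda_{j-1}),
\]
and the second estimate follows.
\end{proof}

\section{Carleson estimates in a collar}\label{sec-carleson}

Let $U=\Sigma\times[0,t_0]$ be a collar on which $g_0=dt^2+\gamma_t$. Fix a smallest scale $\ell_*=2^{-k_*}t_0$. \emph{No constant below depends on $\ell_*$.}

For each $\ell=2^{-k}t_0\ge\ell_*$, choose a maximal $\ell$-separated subset of $\Sigma$. This gives finitely many pairs $Q=(x_Q,\ell_Q)$. Put $\hat Q=B(x_Q,\ell_Q)\times[\ell_Q/2,\ell_Q]$ if $\ell_Q>\ell_*$, and $\hat Q=B(x_Q,\ell_*)\times[0,\ell_*]$ if $\ell_Q=\ell_*$. These boxes cover $U$. We write $\ell$ for $\ell_Q$ when no confusion can arise.

Let $\nu$ be a nonzero finite measure on $\Sigma$. For a nonnegative sequence $m=(m_Q)$, define
\[
\ns(x,r)=\sup_{R\ge r}\Big(\frac rR\Big)^{n+1/4}\nu(B(x,R)),\qquad
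[m]=\sup_{x,r}\frac1{\ns(x,r)}\sum_{\ell_Q\le r,\ x_Q\in B(x,r)}m_Q .
\]
We have $\ns(x,r)\le\theta^*_\nu r^{n-1}$. Also $\ns(x',r')\approx\ns(x,r)$ if $r'\approx r$ and $d(x,x')\lesssim r$. The balls $B(x_Q,R)$ of one generation $\ell$ have overlap $O((R/\ell)^n)$. Treating $R\le r$ and $R>r$ separately, we get
\begin{equation}\label{eq-gen}
\sum_{\ell_Q=\ell,\ x_Q\in B(x,r)}\ns(Q)\lesssim\ns(x,r)\quad(\ell\le r),
\qquad\text{hence}\qquad[\ell_Q^{1/2}\ns(Q)]\lesssim1 .
\end{equation}

\subsection{The boundary measure of a Carleson sequence}
Let $\eta_Q=\eta(d(\cdot,x_Q)/\ell_Q)$, where $\eta$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\E_m=\sum_Q\E_Q,\qquad\E_Q=m_Q\ell_Q^{-n}\eta_Q .
\]

\begin{lemm}\label{lem-loss}
$\|\E_m\|\lesssim[m]\,\|\nu\|$.
\end{lemm}

\begin{proof}
Normalize so that $[m]=\|\nu\|=1$, and write $\E=\E_m$. The terms with $\ell_Q$ above a fixed size have bounded total density, hence bounded norm. By \eqref{eq-sum}, we may therefore assume that $\E$ is supported in a small ball well inside a normal chart, in which we compute $J$.

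For each $Q$, let $R_Q\ge\ell_Q$ attain the supremum in $\ns(Q)$, and put $B_Q^*=B(x_Q,R_Q)$. Then
\begin{equation}\label{eq-RQ}
\ns(x_Q,s)=(s/R_Q)^{n+1/4}\nu(B^*_Q)\qquad\text{for }\ell_Q\le s\le R_Q .
\end{equation}

\emph{Step 1: densities.} Separating the terms with $\ell_Q\le s$ from the others gives
\[
\E(B(x,s))\lesssim\ns(x,s)+s^n\sum_{\ell>s}\ell^{-n}\ns(x,\ell).
\]
Thus $\theta^*_\E\lesssim1$. With \eqref{eq-RQ}, it also gives $\theta_\E(x,s)\lesssim s/R_Q$ for $x$ in the support of $\E_Q$ and $s\ge\ell_Q$. For $s<\ell_Q$, Fubini's theorem gives $\int\theta_\E(x,s)\,d\E_Q\lesssim m_Q\ell_Q^{-n}s\,\E(B(x_Q,3\ell_Q))$. So for all $s>0$,
\begin{equation}\label{eq-dini}
\int\theta_\E(x,s)\,d\E_Q(x)\lesssim\min(1,s/R_Q)\,|\E_Q| .
\end{equation}

\emph{Step 2: transport to $\nu$.} Consider any family of pairs $Q$. By Vitali's lemma, there are disjoint balls $B(x_j,R_j)$ among the corresponding $B_Q^*$ such that each $B_Q^*$ meets one of them of no smaller radius. By \eqref{eq-RQ},
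\[
\sum m_Q\le\sum_j\ns(x_j,2R_j)\lesssim\sum_j\nu(B(x_j,R_j))\le\nu\Big(\bigcup B^*_Q\Big).
\]
Apply the max-flow min-cut theorem to the finitely many cells cut out by the balls $B_Q^*$. It yields measures $\nu_Q$ supported in $B_Q^*$ with $|\nu_Q|=|\E_Q|$ and $\sum_Q\nu_Q\le C\nu$.

\emph{Step 3: the energy.} We verify \eqref{eq-balls}. It suffices to consider a ball $B$ of small radius $r$. Let $\mathcal A$ be the set of $Q$ with $\ell_Q\le r$ whose support meets $B$. Put
\[
h_B=\sum_{\ell_Q>r}\sup_B\E_Q\lesssim\frac1r,\qquad
\F=h_B1_B+\sum_{\mathcal A}\E_Q,\qquad\nu'=\sum_{\mathcal A}\nu_Q .
\]
Then $\E|_B\le\F$. Since each $\eta_Q$ is radially nonincreasing, $|\F|\lesssim\E(CB)$. So it is enough to prove $J(\F)\lesssim|\F|$. The scales $s\ge r$ cause no difficulty, because $\theta_\F(x,s)\lesssim(r/s)^{n-1}$.

For dyadic $s\le r$, cover the support of $\F$ by balls $B_i$ of radius $s$ with bounded overlap. This scale contributes $\lesssim s^{n-1}\sum_i(\beta_\F^2\theta_\F^2)(2B_i)$ to $J(\F)$. Put
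\[
D_i=s^{1-n}\Big((h_B1_B)(2B_i)+\sum_{\mathcal A}\min(1,R_Q/s)^2\,\E_Q(2B_i)\Big).
\]
For the terms with $R_Q\le s$, replace $\E_Q$ by $\nu_Q$. This moves mass by $O(R_Q)$, so
\[
\theta_\F(2B_i)\lesssim\theta_{\nu'}(CB_i)+D_i,\qquad\beta_\F^2(2B_i)\lesssim\beta_{\nu'}^2(CB_i)+D_i .
\]
Since also $\beta_\F^2\lesssim\theta_\F$, it follows that
\[
(\beta_\F^2\theta_\F^2)(2B_i)\lesssim(\beta_{\nu'}^2\theta_{\nu'}^2)(CB_i)+D_i\,\theta_\F(2B_i)^2 .
\]
Multiply by $s^{n-1}$ and sum over $i$ and $s$. The first terms give $O(\|\nu'\|^2|\nu'|)=O(|\F|)$. For the second terms, note that $\theta_\F(x,s)\lesssim\theta_\E(x,s)+s/r\lesssim1$. By \eqref{eq-dini} and Fubini's theorem, they give at most a constant times
\[
\sum_{s\le r}\Big(h_Bs\,|\F|+\sum_{\mathcal A}\min(1,R_Q/s)^2\big(\min(1,s/R_Q)+s/r\big)|\E_Q|\Big)\lesssim|\F| .\qedhere
\]
\end{proof}

\subsection{A divergence equation}
Norms, $\nabla$ and $\dv$ refer to $g_0$. Let $D=\nabla+\omega$ be a smooth connection on $TU$. For a field $Z$ of endomorphisms of $TU$ and an orthonormal frame $e_i$, put
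\[
\dv_DZ=\sum_i\big((\nabla_{e_i}Z)e_i+\omega(e_i)Ze_i\big).
\]
For a vector field $F$, and for $Z$ vanishing on $\Sigma$, define
\[
|F|_Q=\ell_Q\sup_{\hat Q}\big(|F|+t|\nabla F|\big),\qquad
\la Z\ra_Q=\ell_Q\sup_{\hat Q}\big(t^{-1}|Z|+|\nabla Z|\big).
\]
We use a solution operator of Bogovskii's type \cite{Bo} with conic support, as in Mao and Tao \cite{MT}.

\begin{lemm}\label{lem-div}
Suppose $t_0$ and $\sup(t|\omega|+t^2|\nabla\omega|)$ are smaller than a constant depending only on $g_0$. For every smooth $F$ on $U$, there is a smooth $Z$ with
\[
\dv_DZ=F,\qquad Z|_\Sigma=0,\qquad[\ell^{n-1}\la Z\ra_Q^2]\lesssim[\ell^{n-1}|F|_Q^2].
\]
The numbers $\la Z\ra_Q$ depend continuously on $(\omega,F)$ in the $C^1$ topology.
\end{lemm}

\begin{proof}
For a function $f$ on a Euclidean half-space, put
\[
bf(x,t)=\int_0^t\!\int_{\R^n}(z,1)\,\varphi(z)f(x-(t-s)z,s)\,dz\,ds .
\]
This vector field has divergence $f$ and vanishes at $t=0$. To estimate it and its derivative, split the integral at $s=t/2$. In the upper part differentiate $f$. In the lower part differentiate the kernel, which is homogeneous of degree $-n$. This gives
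\begin{equation}\label{eq-b}
t^{-1}|bf|+|\p bf|\lesssim\sup_{B(x,t)\times[t/2,t]}(|f|+t|\p f|)+t^{-n-1}\int_{B(x,t)\times[0,t/2]}|f| .
\end{equation}

Take a partition of unity $\chi_j$ on $\Sigma$ subordinate to charts with orthonormal frames of $TU$. Apply $b$ to the components of $\chi_jF$ multiplied by the volume density, and divide the result by that density. For small $t_0$ this gives endomorphism fields $b_jF$ supported over the charts. They satisfy
\[
\dv_D\sum_jb_jF=F+\mathcal VF,\qquad\mathcal VF=\sum_j(\Gamma_j+\omega)*b_jF,
\]
where $\Gamma_j$ are the connection coefficients of the frames and $*$ denotes a contraction.

Write $P\prec Q$ if $\ell_P\le\ell_Q$ and $d(x_P,x_Q)\le C\ell_Q$. By \eqref{eq-b}, $\la b_jF\ra_Q\lesssim\sum_{P\prec Q}(\ell_P/\ell_Q)^n|F|_P$. The Cauchy--Schwarz inequality then gives
\[
\ell_Q^{n-1}\la b_jF\ra_Q^2\lesssim\sum_{P\prec Q}(\ell_P/\ell_Q)^{1/2}\,\ell_P^{n-1}|F|_P^2 .
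\]
Hence $[\ell^{n-1}\la b_jF\ra_Q^2]\lesssim[\ell^{n-1}|F|_Q^2]$, with a constant independent of $t_0$. Moreover,
\[
|\mathcal VF|_Q\lesssim\big(t_0+\sup(t|\omega|+t^2|\nabla\omega|)\big)\sum_j\la b_jF\ra_Q .
\]
So $\mathcal V$ has norm at most $1/2$ for the norm $[\ell^{n-1}|F|_Q^2]^{1/2}$. We take $Z=\sum_jb_j(I+\mathcal V)^{-1}F$. The estimate and the continuity follow from the Neumann series.

Finally, $\mathcal V$ is a Volterra operator: $\|\mathcal VF(\cdot,t)\|_{C^k}\le C_{k,\omega}\int_0^t\|F(\cdot,s)\|_{C^k}ds$. So the series converges with all tangential derivatives. Smoothness in $t$ follows by differentiating the equation.
\end{proof}

\section{Deformation of the metric near the boundary}\label{sec-deform}

We now prove Theorem \ref{thm-deform}. Fix $t_0<\delta$ as in Lemma \ref{lem-div}. From now on constants may depend on $t_0$ and $\delta$, but not on $\ep$, $h$ or $\ell_*$. Let $\ep$ be small and $\Rz(h)\le\ep$. Choose $\ell_*$ so that $\ell_*^k|\nabla^kh|\le\ep$ for $k=1,2,3$. Let
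\[
\mathcal M=\{m=(m_Q):\ m_Q\ge0,\ \Rz(\E_m)\le\ep\}.
\]
The function $m\mapsto\Rz(\E_m)$ is continuous, homogeneous of degree one, and positive for $m\ne0$. So $\mathcal M$ is homeomorphic to a simplex. To each $m\in\mathcal M$ we will associate a metric $g$. Put
\[
\nu=h+\ep+\E_m ,
\]
and use this measure in $\ns$ and $[\,\cdot\,]$. By Proposition \ref{prop-norm} and \eqref{eq-sum}, and because $\nu\ge\ep+\E_m$,
\begin{equation}\label{eq-nu}
\|\nu\|\lesssim\ep,\qquad\ep\ell^n\lesssim\ns(Q)\lesssim\ep\ell^{n-1},\qquad[m]\lesssim1 .
\end{equation}

\subsection{The potential}
Let $\chi$ be a cut-off function equal to one near $0$ and supported below the injectivity radius of $\Sigma$. Let $\zeta(t)$ be a cut-off function equal to one on $[0,t_0/2]$ and to zero near $t_0$. Regarding $K$ as a function of $|z|$ and $t$, define
\[
W(x,t)=\zeta(t)\int_\Sigma\chi(d(x,a))\,K(d(x,a),t)\,d\nu(a),\qquad S=\nabla^2W .
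\]
Let $\nu_x$ be the push-forward of $\chi(d(x,\cdot))\nu$ to $T_x\Sigma$ by $\exp_x^{-1}$. Its density is smooth and depends smoothly on $x$, and
\begin{equation}\label{eq-Wsmooth}
W(x,t)=\zeta(t)\iint\varphi(z)\Gamma(z')\,\nu_x(tz-z')\,dz\,dz' .
\end{equation}
So $W$ is smooth up to $\Sigma$, and $\p_tW=0$ there. The Laplacian of $\chi(d)\Gamma(d)$ is a Dirac mass plus $O(d^{2-n})$. Therefore
\begin{equation}\label{eq-trS}
\tr_\gamma S=\Delta_\gamma W=\nu+O(\ep)\qquad\text{on }\Sigma .
\end{equation}

Let $\wedge^kS$ denote the tensor of $k\times k$ minors of $S$, and put $\vartheta_Q=\sum_{k\ge0}2^{-k}\theta_\nu(x_Q,2^k\ell)$.

\begin{prop}\label{prop-S}
There are numbers $0\le e_Q\le s_Q\lesssim\ep$, continuous in $m$, such that on $\hat Q$,
\begin{gather}
\ell(|\nabla W|+|S|)+\ell^2|\nabla S|\lesssim\vartheta_Q\lesssim\ep,\label{eq-S1}\\
\ell^2|{\wedge^2S}|+\ell^3|\nabla{\wedge^2S}|\lesssim s_Qe_Q,\qquad\ell^3|{\wedge^3S}|\lesssim s_Qe_Q^2 .\label{eq-S2}
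\end{gather}
Moreover,
\begin{equation}\label{eq-S3}
[\ell^{n-1}s_Qe_Q^2]\lesssim\ep^2,\qquad[\ell^{n-1/2}\vartheta_Q^{3/2}]\lesssim\ep^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Size.} If $\ell>\ell_*$, then \eqref{eq-S1} follows from \eqref{eq-K}. Suppose $\ell=\ell_*$. On $B(x_Q,10\ell)$ we have $\ell^{k+1}|\nabla^k\nu|\lesssim\vartheta_Q$ for $k\le3$. This holds for $h+\ep$ by the choice of $\ell_*$, and for $\E_m$ because $m_P\lesssim\nu(B(x_P,\ell_P))$. Split $\nu$ with a cut-off function in this ball. Use \eqref{eq-K} for the far part, and differentiate \eqref{eq-Wsmooth} for the near part. When $n=2$, first subtract the constant $\Gamma(\ell)$ from $\Gamma$ in the near part. This proves \eqref{eq-S1}.

Since $\theta_\nu(x_Q,2^k\ell)\lesssim\ep^{1/3}\big(2^{5k/4}\ell^{1-n}\ns(Q)\big)^{2/3}$, we have
\begin{equation}\label{eq-vartheta}
\ell^{n-1}\vartheta_Q^{3/2}\lesssim\ep^{1/2}\ns(Q).
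\end{equation}
With \eqref{eq-gen}, this gives the second bound in \eqref{eq-S3}.

For $\ell=\ell_*$ take $s_Q=e_Q=\vartheta_Q$. Then \eqref{eq-S2} is immediate. By \eqref{eq-vartheta} and \eqref{eq-gen}, this single generation contributes $O(\ep^2)$ to $[\ell^{n-1}s_Qe_Q^2]$. From now on let $\ell>\ell_*$.

\emph{Minors.} Define $\alpha_\nu(x,r)$ in normal coordinates at $x$ for $r\le r_0$, and put $\alpha_\nu=\theta_\nu$ for $r>r_0$. Replacing a change of charts by its affine approximation changes a test function at scale $r$ by $O(r)$. Hence
\begin{equation}\label{eq-alphachart}
\alpha_\nu(x,r)\lesssim\alpha_\nu(x',Cr)+\ep r\qquad\text{if }d(x,x')\lesssim r,
\end{equation}
and either side may be computed in any fixed chart. Put
\[
e_Q=\ep\ell^{3/4}+\sum_{k\ge0}2^{-k}\alpha_\nu(x_Q,2^k\ell),\qquad s_Q=\theta_\nu(x_Q,5\ell)+e_Q .
\]

Let $(x,t)\in\hat Q$. In normal coordinates at $x$ we can write $d(z,a)=|M(z,a)(z-a)|$ with a smooth matrix $M=I+O(|z|+|a|)$. By \eqref{eq-K}, for $j=0,1$,
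\[
|\nabla^jS(x,t)-\p^jS_{\nu_x}(0,t)|\lesssim\int(d(x,a)+t)^{1-n-j}\,d\nu(a)\lesssim\ep\,\ell^{-1/4-j}.
\]
This bound also covers the Christoffel symbols and the derivatives of $\chi$ and $\zeta$. Now apply Lemma \ref{lem-rank} to $\nu_x$, and use \eqref{eq-alphachart}. We find that the $1$-jet of $\ell S$ at $(x,t)$, measured at scale $\ell$, is within $O(e_Q)$ of the $1$-jet of a field of rank at most one and of size $O(s_Q)$. This gives \eqref{eq-S2}.

\emph{Summation.} Write $\alpha_{Q,k}=\alpha_\nu(x_Q,2^k\ell)$. By H\"older's inequality and $\alpha\le\theta$,
\begin{equation}\label{eq-se}
s_Qe_Q^2\lesssim\theta_\nu(x_Q,5\ell)\sum_k2^{-k}\alpha_{Q,k}^2+\sum_k4^{-k}\theta_\nu(x_Q,2^k\ell)\,\alpha_{Q,k}^2+\ep^3\ell^{3/2}.
\end{equation}
Multiply by $\ell^{n-1}$ and sum over $\ell\le r$ and $x_Q\in B(x,r)$, where we may assume $r\lesssim1$. The last term is handled by \eqref{eq-nu} and \eqref{eq-gen}.

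For the terms with $2^k\ell\le r$, apply Lemma \ref{lem-alpha} in charts to the restriction of $\nu$ to $B(x,C'r)$. It gives
\[
\sum_{R\le r\text{ dyadic}}\int_{B(x,Cr)}\big(\alpha_\nu(a,CR)+\ep R\big)^2d\nu(a)\lesssim\ep^2\ns(x,r).
\]
We combine this with \eqref{eq-alphachart}. For fixed $k$, the first sum in \eqref{eq-se} contributes $O(2^{-k}\ep^2\ns(x,r))$. So does the second, since $\ell^{n-1}\theta_\nu(x_Q,2^k\ell)=2^{-k(n-1)}\nu(B(x_Q,2^k\ell))$ and these balls have overlap $O(2^{kn})$.

For the terms with $R=2^k\ell>r$, use $\alpha\lesssim\ep$. The generation $\ell$ then contributes at most a constant times
\[
\ep^2\,\frac\ell r\Big(\nu(B(x,6r))+\sum_{R>r}(r/R)^{n+1}\nu(B(x,2R))\Big)\lesssim\ep^2\,\frac\ell r\,\ns(x,r).
\]
Summing over $k$ in the first case and over $\ell$ in the second completes the proof.
\end{proof}

\subsection{Curvature formulae}
Regard $S$ as a symmetric endomorphism. Define a metric connection $D=\nabla+\omega$ by
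\[
\omega(X)Y=\la SX,Y\ra\,\p_t-\la\p_t,Y\ra\,SX .
\]
For a field $A$ of endomorphisms close to $I$, put $g=g_0(A\cdot,A\cdot)$ and
\[
\tau_A(X,Y)=D_X(AY)-D_Y(AX)-A[X,Y],\qquad V_A=A^{-1}\dv_D\cof A,
\]
where $\cof A=(\det A)(A^{-1})^T$. Let $\sigma_k$ be the elementary symmetric functions, and let $T_2=\sigma_2(S)I-\sigma_1(S)S+S^2$ be the second Newton tensor. It is linear in $\wedge^2S$. Put $A_1=I-tS$.

The proof of the next lemma starts from the classical splitting of scalar curvature into a divergence and a quadratic form in the torsion; compare \cite{Ne}.

\begin{lemm}\label{lem-curv}
The field $V_A$ is linear in $\tau_A$, with coefficients that are smooth functions of $A$. We have
\begin{equation}\label{eq-tau}
\tau_{A_1}(X,Y)=t\big(\la SY,\p_t\ra SX-\la SX,\p_t\ra SY\big)-t\,\mathrm{Rm}(X,Y)\nabla W .
\end{equation}
If $|A-I|\lesssim\ep$, then
\begin{equation}\label{eq-R}
\begin{split}
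R_g\det A={}&R_{g_0}-2\dv\big(V_A+tT_2\p_t\big)+O\big(\ep+|S|+|\nabla W|\big)\\
&+O\big(|\tau_A|^2+t|{\wedge^3S}|+|A-A_1||{\wedge^2S}|\big).
\end{split}
\end{equation}
If $A=I$ on $\Sigma$, then
\begin{equation}\label{eq-H}
H_g=H_{g_0}+\tr_\gamma S-\la V_A,\p_t\ra .
\end{equation}
\end{lemm}

\begin{proof}
The connection $\bar\nabla=A^{-1}DA$ preserves $g$ and has torsion $A^{-1}\tau_A$. So the Levi-Civita connection of $g$ is $\bar\nabla+\mathcal C$, where $\mathcal C$ is linear in $\tau_A$. Let $e_a$ be a $g_0$-orthonormal frame which is $D$-parallel at a given point. Put $\bar e_a=A^{-1}e_a$ and $\bar V=-\sum_b\mathcal C(\bar e_b)\bar e_b$. At that point,
\[
g(\bar V,\bar e_a)\det A=(\dv_g\bar e_a)\det A=\dv\big((\cof A)^Te_a\big)=\la\dv_D\cof A,e_a\ra .
\]
Thus $V_A=(\det A)\bar V$, which proves the first assertion.

If $A=I$ on $\Sigma$, then $H_g=-\sum_{i\le n}\la(D_{e_i}+\mathcal C(e_i))\p_t,e_i\ra$ for a frame tangent to $\Sigma$. This is \eqref{eq-H}.

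In $\tau_{A_1}$, the terms $-dt(X)SY+dt(Y)SX$ that come from differentiating $t$ cancel against $\omega(X)Y-\omega(Y)X$. The remaining terms give \eqref{eq-tau}.

Comparing the curvatures of $\bar\nabla$ and $\bar\nabla+\mathcal C$ gives
\[
R_g=\bar R-2\dv_g\bar V+O(|\tau_A|^2),\qquad\bar R=\sum_{a,b}\la \mathrm{Rm}^D(\bar e_a,\bar e_b)e_b,e_a\ra .
\]
Here $(\det A)\dv_g\bar V=\dv V_A$. We have $\mathrm{Rm}^D(X,Y)=\mathrm{Rm}(X,Y)+d^\nabla\omega(X,Y)+[\omega(X),\omega(Y)]$. Because $S$ is a Hessian, $d^\nabla\omega=O(|S|+|\nabla W|)$. Let $\Pi$ be the orthogonal projection onto $\p_t^\perp$. Then
\[
[\omega(X),\omega(Y)]=\la\Pi SX,\cdot\ra\,\Pi SY-\la\Pi SY,\cdot\ra\,\Pi SX,
\]
and therefore $\bar R=R_{g_0}-2\sigma_2(\Pi SA^{-1})+O(\ep+|S|+|\nabla W|)$.

Replacing $A$ by $A_1$ changes $\sigma_2(\Pi SA^{-1})\det A$ by $O(|A-A_1||{\wedge^2S}|)$. For $A_1$, this quantity is the coefficient of $s^2$ in
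\[
\det(A_1+s\Pi S)=\sum_k\tr\big({\wedge^k(s\Pi-tI)}\circ{\wedge^kS}\big).
\]
Since $t|S|\lesssim\ep$, that coefficient is $\sigma_2(\Pi S)+O(t|{\wedge^3S}|)$. Finally, $\sigma_2(\Pi S)=\la T_2\p_t,\p_t\ra$. Using again that $S$ is a Hessian, $\dv T_2=O(|S||\nabla W|)$. So $\sigma_2(\Pi S)=\dv(tT_2\p_t)+O(|S|+|\nabla W|)$, and \eqref{eq-R} follows.
\end{proof}

\subsection{The correction}
Write the volume element of $g_0$ as $\jmath\,d\sigma\,dt$. Let $\xi$ be smooth and nonincreasing, with $\xi(s)=1-s/2$ on $[0,1]$ and $\xi=0$ on $[2,\infty)$. Define
\[
v=-\jmath^{-1}\sum_Q\E_Q(x)\,\xi(t/\ell_Q)\,\p_t .
\]
Every term has nonnegative divergence, and
\begin{equation}\label{eq-v}
\dv v\gtrsim m_Q\ell^{-n-1}\ \text{ on }\hat Q,\qquad\la v,\p_t\ra=-\E_m\ \text{ on }\Sigma .
\end{equation}

We have $|v|_Q\lesssim\ell_Q\sum_Pm_P\ell_P^{-n}$, where the sum is over $\ell_P\ge\ell_Q/4$ with $d(x_P,x_Q)\lesssim\ell_P$. Since $m_P\lesssim\ep\ell_P^{n-1}$, the Cauchy--Schwarz inequality gives
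\[
\ell_Q^{n-1}|v|_Q^2\lesssim\ep\sum_P(\ell_Q/\ell_P)^{n+1/2}m_P .
\]
Sum over $\ell_Q\le r$ and $x_Q\in B(x,r)$. Use $[m]\lesssim1$ for $\ell_P\le r$, and $m_P\lesssim(\ell_P/r)^{n+1/4}\ns(x,r)$ for $\ell_P>r$. The result is
\begin{equation}\label{eq-vC}
[\ell^{n-1}|v|_Q^2]\lesssim\ep .
\end{equation}

Now put
\[
Y=tT_2\p_t+v,\qquad F=-A_1(V_{A_1}+Y).
\]
By \eqref{eq-tau} and Proposition \ref{prop-S}, $|F|_Q+|Y|_Q\lesssim s_Qe_Q+\ep\ell+|v|_Q$. So $[\ell^{n-1}|F|_Q^2]\lesssim\ep$, by \eqref{eq-S3}, \eqref{eq-vC}, \eqref{eq-nu} and \eqref{eq-gen}. By \eqref{eq-S1}, Lemma \ref{lem-div} applies to $D$. It gives $Z$ with $\dv_DZ=F$ and $Z|_\Sigma=0$. Writing $z_Q=\la Z\ra_Q$ and using \eqref{eq-nu}, we have
\begin{equation}\label{eq-z}
[\ell^{n-1}z_Q^2]\lesssim\ep,\qquad z_Q+|F|_Q\lesssim\ep .
\end{equation}

The map $\cof$ is a local diffeomorphism at $I$. So we may define $A$ and $g$ by
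\[
\cof A=\cof A_1+\zeta Z,\qquad g=g_0(A\cdot,A\cdot).
\]
The metric $g$ is smooth, it equals $g_0$ at $t=0$ and near $t=t_0$, and $|g-g_0|\lesssim\ep$. We extend it by $g_0$ to $\Omega$. On $\hat Q$,
\[
t^{-1}|A-A_1|+|\nabla(A-A_1)|\lesssim z_Q/\ell,\qquad\ell|\tau_A|\lesssim s_Qe_Q+\ep\ell+z_Q .
\]

For $t\ge t_0/2$, the field $V_A=A^{-1}(A_1V_{A_1}+\zeta F+\zeta'Z\p_t)$ is $O(\ep)$ in $C^1$. Hence $R_g=R_{g_0}+O(\ep)$ there, by \eqref{eq-R}.

For $t\le t_0/2$ we have $V_A=-A^{-1}A_1Y$, so that
\[
V_A+tT_2\p_t=-v+(I-A^{-1}A_1)Y .
\]
The divergence of the last term is $O(z_Q|Y|_Q\ell^{-2})$. By \eqref{eq-S1} and Young's inequality, the term $O(|S|+|\nabla W|)$ in \eqref{eq-R} is at most $\delta/4+C(\vartheta_Q/\ell)^{3/2}$. So for small $\ep$, on $\hat Q\cap\{t\le t_0/2\}$,
\begin{equation}\label{eq-Rfinal}
R_g\det A\ge R_{g_0}-\frac\delta2+2\dv v-C\ell^{-2}\big(s_Qe_Q^2+z_Q^2+|v|_Q^2+\ell^{1/2}\vartheta_Q^{3/2}\big).
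\end{equation}
On $\Sigma$ we have $V_A=-v$. Thus \eqref{eq-H}, \eqref{eq-trS} and \eqref{eq-v} give
\begin{equation}\label{eq-Hfinal}
H_g=H_{g_0}+\nu-\E_m+O(\ep)=H_{g_0}+h+O(\ep).
\end{equation}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem \ref{thm-deform}]
The constants in \eqref{eq-v} and \eqref{eq-Rfinal} are uniform in $\ep$ and in $m\in\mathcal M$. So we can fix $C_0$ such that the last two terms of \eqref{eq-Rfinal} have nonnegative sum whenever $m_Q\ge\Phi(m)_Q$, where
\[
\Phi(m)_Q=C_0\,\ell^{n-1}\big(s_Qe_Q^2+z_Q^2+|v|_Q^2+\ell^{1/2}\vartheta_Q^{3/2}\big).
\]
The map $\Phi$ is continuous on $\mathcal M$. By \eqref{eq-S3}, \eqref{eq-vC} and \eqref{eq-z}, $[\Phi(m)]\lesssim\ep^{1/2}$. Lemma \ref{lem-loss} and Proposition \ref{prop-norm} then give
\[
\Rz(\E_{\Phi(m)})\lesssim[\Phi(m)]\,\|\nu\|\lesssim\ep^{3/2}.
\]
So $\Phi$ maps $\mathcal M$ into itself if $\ep$ is small, depending only on $g_0$ and $\delta$. By Brouwer's theorem it has a fixed point.

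The metric $g$ associated to a fixed point satisfies $R_g\det A\ge R_{g_0}-\delta/2$ and \eqref{eq-Hfinal}. Since $\det A=1+O(\ep)$, it has all the required properties when $\ep$ is small.
\end{proof}

\section{Applications to fill-ins}\label{sec-apps}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(i) Let $(\Omega,g)$ be a spin fill-in. We claim that the inequality of Theorem \ref{thm-HM} holds for spinor fields on $\Sigma$. This is immediate if $\Sigma_H=\emptyset$. Otherwise, let $u$ be harmonic with $u=0$ on $\Sigma$ and $u=1$ on $\Sigma_H$. For small $s>0$, the metric $(1+su)^{4/(n-1)}g$ has nonnegative scalar curvature. By Hopf's lemma, its whole boundary has positive mean curvature. Apply Theorem \ref{thm-HM} to this metric and let $s\to0$.

The inequality says that $\D$ is invertible on $\Sigma$ and that $H^{1/2}\D^{-1}H^{1/2}$ has norm at most $2$. There are only finitely many spin structures on $\Sigma$. So Proposition \ref{prop-norm} gives $\Rz(H)\le C$.

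(ii) Solve $\Delta u=-1$ on $(\Omega,g_0)$ with $u=0$ on $\Sigma$ and with the Neumann condition on $\Sigma_H$. After replacing $g_0$ by $(1+su)^{4/(n-1)}g_0$ for small $s>0$, we may assume that $R_{g_0}>0$ as well as $H_0>0$. Choose $\delta$ smaller than $\min R_{g_0}$, $\min H_0$ and the distance from $\Sigma$ to $\Sigma_H$. Let $c$ be the constant $\ep$ of Theorem \ref{thm-deform}.

If $\Rz(H)\le c$, that theorem with $h=H$ gives a fill-in with positive scalar curvature and mean curvature greater than $H$. By the deformation theorem of B\"ar and Hanke \cite{BH}, a metric of positive scalar curvature can be changed near $\Sigma$, keeping positive scalar curvature and the induced metric, so that the second fundamental form becomes any prescribed tensor of smaller trace. Prescribing $\frac1nH\gamma$ completes the proof.
\end{proof}

\begin{rema}
By \eqref{eq-threshold} and \eqref{eq-sum}, the thresholds satisfy
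\[
\lambda_0(H_1+H_2)^{-1}\lesssim\lambda_0(H_1)^{-1}+\lambda_0(H_2)^{-1}.
\]
Thus, if two positive functions are realized by spin fill-ins, so is a fixed multiple of their sum.
\end{rema}

\begin{proof}[Proof of Theorem \ref{thm-cap}]
By theorems of Tolsa for $n=2$ (see \cite{T2}) and of Volberg \cite{V} in general, $\mathrm{cap}(E)$ is comparable to the supremum of $|\mu|$ over measures on $E$ with $\theta^*_\mu\le1$ and $\|R_\mu\|\le1$. By \eqref{eq-euc}, we may replace these two conditions by $\|\mu\|\le1$.

For the upper bound, choose open sets $O_k$ shrinking to $E$ and mean curvatures $H_k>0$ of spin fill-ins with $\int_{O_k}H_k\to\Lambda(E)$. By Theorem \ref{thm-main}(i), $\|H_k1_{O_k}\|\lesssim1$. A subsequence of $H_k1_{O_k}\,d\sigma$ converges weakly to a measure $\mu$ on $E$ of mass $\Lambda(E)$. The growth bound passes to the limit. So do the $L^2$ bounds \eqref{eq-euc} for the smoothly truncated Riesz kernels, which are continuous and uniformly admissible. Smooth and sharp truncations differ by an operator of norm $O(\theta^*_\mu)$. Hence $\|\mu\|\lesssim1$, and $\Lambda(E)\lesssim\mathrm{cap}(E)$.

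For the lower bound, let $\mu\neq0$ be supported on $E$ with $\|\mu\|\le1$, and let $O\supset E$ be open. Put $m_Q=\mu(B(x_Q,\ell_*))$ if $\ell_Q=\ell_*$, and $m_Q=0$ otherwise. With $\nu=\mu$ we have $[m]\lesssim1$, so $\|\E_m\|\lesssim1$ by Lemma \ref{lem-loss}. If $\ell_*$ is small, then $\E_m$ is supported in $O$, and $|\E_m|\gtrsim|\mu|$. By Theorem \ref{thm-main}(ii), the function $H=c'(1+\E_m)$ has a spin fill-in for a fixed $c'>0$. Hence $\Lambda(E)\gtrsim|\mu|$, and so $\Lambda(E)\gtrsim\mathrm{cap}(E)$.

The last assertion follows from the theorem of Nazarov, Tolsa and Volberg \cite{NToV}, due to David and Mattila when $n=2$. It states that a compact $E\subset\R^n$ with $\mathcal H^{n-1}(E)<\infty$ is removable for Lipschitz harmonic functions, that is, has $\mathrm{cap}(E)=0$, if and only if it is purely $(n-1)$-unrectifiable.
\end{proof}

\end{document}
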